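# Queue sizes in switched networks grow only logarithmically with the number of constraints

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a single-hop switched network with $N$ queues and load $\rho$, whose admissible region is described by $J$ linear constraints and whose schedules serve at most $K$ queues. Shah, Walton and Zhong gave a policy with expected total queue size at most $J/(2(1-\rho))+K(N+2)$. We give an online policy with expected total queue size $O\big(K\log(N+J)\log^4(2N)/(1-\rho)\big)$, for every network, every load and all arrival rates. Order $K/(1-\rho)$ is unavoidable in every network, and in some networks so is the factor $\log(N+J)$. The policy also attains the optimal tail exponent in every network.

## 1. Introduction

In a switched network, $N$ queues compete for service in slotted time. A set $\mathcal S$ of schedules lists the groups of queues that can be served together, and a policy picks one schedule in each slot. Input-queued switches and wireless networks with interference are the standard examples. We ask how the smallest achievable mean total queue size depends on $\mathcal S$ and on the load $\rho$.

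One lower bound is immediate. Suppose that the largest schedule serves $K$ queues and that all traffic goes to these queues. The network then consists of $K$ parallel $M/D/1$ queues, and it holds on the order of $K\rho/(1-\rho)$ packets.

For an upper bound, describe the convex hull of $\mathcal S$ by $J$ constraints, with loads $\tilde\rho_j\le\rho$. Shah, Walton and Zhong [18, Theorem 5.2] constructed a policy whose stationary queue sizes satisfy
$$
\mathbb E\sum_iQ_i\le\frac12\sum_{j=1}^J\frac{\tilde\rho_j}{1-\tilde\rho_j}+K(N+2).\tag{1}
$$
Its tail exponent is $-\theta^*$, where $\theta^*>0$ solves $\rho(e^\theta-1)=\theta$.

An input-queued switch has $J=2K$, so there (1) has the right order as $\rho\to1$. In general, however, $J$ can be far larger than $K$. The additive term can dominate unless $\rho$ is very close to 1. The tail exponent was shown to be optimal only for constraints with coefficients in $\{0,1\}$.

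Our main result is a policy for which
$$
\mathbb E\sum_iQ_i\le C\,\frac{K\rho}{1-\rho}\,\log(N+J)\,\log^4(2N),\tag{2}
$$
with $C$ an absolute constant. Thus the immediate lower bound is correct up to polylogarithmic factors, at all loads, in every network with at most quasi-polynomially many constraints. The factor $\log(N+J)$ cannot be reduced in general. We also identify the optimal tail exponent of every network, and show that the same policy attains it.

The analysis has a geometric part and a dynamic part. The geometric part shows that the fluctuations of a Poisson sample, as the constraints see them, can be almost cancelled by changing each arrival rate by a bounded proportion. It relies on the admissible region having both few facets and integral vertices. The dynamic part applies this cancellation on all dyadic time scales at once and converts the result into schedules.

### 1.1. Organization

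Section 2 sets out the model and Section 3 reviews earlier work. Section 4 states the geometric results. Section 5 describes the policy, states Theorem 5.1, discusses its optimality and proves it. Section 6 lists what remains open. The appendices contain the remaining proofs.

**Notation.** We write $|x|=\sum_i|x_i|$, and $\|x\|_2$ for the Euclidean norm. Vector inequalities and $[x]^+$ are componentwise, and $e_i$ is a unit vector. For a random variable, $\|\xi\|_{(q)}=(\mathbb E|\xi|^q)^{1/q}$. We call $\xi$ subgaussian with parameter $v$ if $\mathbb Ee^{t\xi}\le e^{t^2v^2/2}$ for all $t$.

A *Poisson set with mean $x$* contains independent Poisson$(x_i)$ numbers of packets of the types $i=1,\dots,N$. A set of packets and its vector of counts share a symbol. The letters $c$ and $C$ denote positive absolute constants whose values may change.

## 2. Switched network model

### 2.1. Dynamics and arrivals

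The set $\mathcal S\subset\{0,1\}^N$ contains the unit vectors and every sub-schedule of its members. The arrival processes $A_i(t)$ are independent Poisson processes with rates $\lambda_i$, not all zero. If the schedule $\sigma(\tau)\in\mathcal S$ is used at the integer time $\tau$, then
$$
Q(\tau+1)=[Q(\tau)-\sigma(\tau)]^++A(\tau+1)-A(\tau),\qquad Q(0)=0.\tag{3}
$$
An *online* policy bases $\sigma(\tau)$ on $\lambda$, the arrivals up to time $\tau$, and private randomness. For any policy we put
$$
\overline Q=\limsup_{n\to\infty}\frac1n\sum_{\tau<n}\mathbb E|Q(\tau)|.
$$

### 2.2. Constraints and load

Write the convex hull of $\mathcal S$ as
$$
\langle\mathcal S\rangle=\{x\in\mathbb R_+^N:Rx\le\mathbf 1\},\qquad R\in[0,1]^{J\times N},\tag{4}
$$
and let $R_j$ be the $j$th row of $R$. In [18] the bounds $x_i\le1$ are listed separately, which changes $J$ by at most $N$. Define
$$
\tilde\rho_j=R_j\lambda,\qquad s_j=1-\tilde\rho_j,\qquad \rho=\max_j\tilde\rho_j,\qquad \varepsilon=1-\rho,
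$$
$$
K=\max_{\sigma\in\mathcal S}|\sigma|,\qquad h(\eta)=\max_{\sigma\in\mathcal S}\eta\cdot\sigma .
$$
We assume $\rho<1$. Since $\lambda/\rho\in\langle\mathcal S\rangle$, we have $|\lambda|\le\rho K$. Also $K\le J$, because a vertex of (4) has at most $J$ nonzero coordinates.

### 2.3. A motivating example

In the independent-set model of a wireless network, the queues are the vertices of an interference graph and the schedules are its independent sets. If the graph is perfect, the rows of $R$ can be taken to be the indicators of its maximal cliques [5].

Place $N=2k$ links on a line, and let distinct links $i,i'$ interfere when $|i-i'|<k$. Then $K=2$ and $J=k+1$. At rates $\lambda_i=\rho/k$, all $J$ constraints have load $\rho$, and they are linearly independent. The mean queue size under the policy of [18] is at least the first term of (1), so here it is of order $N/(1-\rho)$. The bound (2) is $O(\log^5N/(1-\rho))$.

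## 3. Related works

For general networks, the benchmarks are (1) and the $O(N/(1-\rho))$ Lyapunov bound for suitably weighted maximum weight policies, which originate in [20]. Heavy-traffic analyses of maximum weight scheduling cover networks with a single bottleneck [19], input-queued switches [11], and certain linear combinations of queue sizes in generalized switches [8].

Bounds that hold jointly in the size and the load have been sought mainly for the $n\times n$ switch, where order $n/(1-\rho)$ was conjectured in [16]. Batching policies gave a series of improvements [13, 17, 22]. Most recently, Ameen and Wang [2] obtained $O\big(n(1-\rho)^{-1-\delta}\log\frac n{1-\rho}\big)$ for every fixed $\delta>0$ under uniform traffic, using recursive batching. For the switch, (2) gives $O(n\log^5(2n)/(1-\rho))$ for all rate matrices. Our policy also uses a hierarchy of time scales, but it uses no property of matchings.

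Venkataramanan and Lin [21] showed that maximum weight scheduling with weights $Q_i^\alpha$ optimizes the tail exponent of the $\ell_{1+\alpha}$ norm of the queue vector. As $\alpha\to0$, this approaches the optimum for the total queue size. Sadiq and de Veciana [15] attained the optimum for two queues with a pseudo-logarithmic rule. We borrow the idea of logarithmic weights, but use them only rarely, so that the mean is essentially unaffected.

Several tools come from other fields. Lemma A.1 adapts the offset symmetrization of Liang, Rakhlin and Sridharan [10]. Lemma A.2 is a weighted form of the random submatrix estimates of Bourgain and Tzafriri [4] and Rudelson and Vershynin [14]. The successive corrections in Proposition 4.2 resemble Gross's golfing scheme [7]. Since $\log|\mathcal S|\le K\log(N+1)$, the shape of (2) recalls the Figiel–Lindenstrauss–Milman inequality [6], which bounds the dimension of a symmetric polytope by a constant times the product of the logarithms of its numbers of vertices and facets. We do not use that inequality.

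## 4. Absorbing Poisson fluctuations

Delete the queues with $\lambda_i=0$, and then the redundant rows of $R$. A facet is determined by $N$ vertices, so now $J\le2^{N^2}$. Set
$$
L=\lceil C_0\log(2N)\rceil,\qquad \Lambda=L+\log J,\qquad \Delta=C_1L^4\Lambda,\qquad \Omega=e^{L/100}.
$$
The absolute constants $C_1,C_2,C_3$ are chosen large, in this order. The constant $C_0$ is chosen last, so large that each of the finitely many polynomials in $N,L,\Lambda$ that occur below is at most $\Omega^{1/4}$. Inside proofs, $C$ does not depend on $C_0$.

We measure errors on the time scale $M$ by the seminorm
$$
[v]_M=\max_j\frac{|R_jv|}{\sqrt{Ms_j+\Delta}},
$$
which is nonincreasing in $M$.

In $M$ slots, the work brought to a constraint can fluctuate by order $\sqrt M$. The next result, proved in Appendix A, removes almost all of this fluctuation from all nearly tight constraints at once.

**Proposition 4.1.** *Let $0<M\le\Omega$, and let $X$ be a Poisson set with mean $M\lambda$. There is a decomposition*
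$$
X-M\lambda=a_M(X)+g_M(X)
$$
*with the following properties.*

1. *$\mathbb Ea_M(X)=0$ and $-M\lambda/4\le a_M(X)\le M\lambda/4$. If $M\le1$, then $a_M=0$.*
2. *If $X_1,\dots,X_r$ are independent copies of $X$ and $\sum_k\gamma_k^2\le1$, then*
$$
\Big\|\Big[\sum_k\gamma_kg_M(X_k)\Big]_M\Big\|_{(2L)}\le C\sqrt\Lambda .\tag{5}
$$

The vector $a_M$ is fractional, and it may charge types of which no packet is present. Since it is bounded by a multiple of $\lambda$, however, it can be imitated by whole packets from a fresh sample.

**Proposition 4.2.** *Let $0<M\le\Omega$ and $\frac34M\lambda\le y\le\frac54M\lambda$. From a Poisson set with mean $2M\lambda$ one can select, using independent randomness, a subset $F$ such that*
$$
\big\|[F-y]_M\big\|_{(2L)}\le CL\sqrt\Lambda.
$$

*Proof.* Put $m_k=2^{-k}M$. By random marking, extract disjoint independent Poisson sets $Y_k$ with means $2m_k\lambda$, for $k=1,\dots,L$. Start with
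$$
\nu_1=y-\sum_{k=2}^Lm_k\lambda\in[0,2m_1\lambda].
$$
Given the earlier steps, thin $Y_k$ to a Poisson set $F_k$ with mean $\nu_k$. Let $\bar a_k$ be the conditional expectation of $a_{2m_k}(Y_k)$ given $F_k$ and the earlier steps, and put $\nu_{k+1}=m_{k+1}\lambda-\bar a_k$. By Proposition 4.1, $0\le\nu_{k+1}\le2m_{k+1}\lambda$, so the construction can continue.

Let $F=\bigcup_kF_k$. Since $2m_L\le1$, we have $\bar a_L=0$, and hence
$$
F-y=\sum_{k=1}^L(F_k-\nu_k-\bar a_k).
$$
Given the earlier steps, $Y_k-F_k$ is independent of $F_k$. The $k$th term is therefore a conditional expectation of $g_{2m_k}(Y_k)$. Now apply Jensen's inequality, (5) with $r=1$, and the triangle inequality. ∎

Let $\chi(G)$ be the least number of schedules whose sum is $G\in\mathbb Z_+^N$. The following lemma is proved in Appendix B.

**Lemma 4.3.** *If $M\le\Omega$ is a positive integer and $RG\le M\mathbf 1$, then $\chi(G)\le M+CL\Lambda$.*

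## 5. Main result: The policy and its guarantees

### 5.1. The policy

We define a base policy, which controls the mean, and then add a safeguard, which controls the tail. If $|\lambda|\le1/2$, the base policy serves one packet whenever the network is nonempty. Otherwise, let
$$
D=C_3L^4\Lambda/\varepsilon .
$$
Call the load *moderate* if $9D\le\Omega$, and *heavy* otherwise. Put
$$
T=\begin{cases}\lceil8D\rceil&\text{(moderate load)},\\ \lceil D^2/\sqrt\Omega\,\rceil&\text{(heavy load)},\end{cases}
\qquad m=\big\lceil(C_2LT/D)^2\big\rceil,\qquad M_l=2^{-l}T/m.
$$
Let $\ell$ be the least $l\ge0$ with $M_l\le1$. In both cases $T\ge8D$, $M_0\le\Omega$ and $2^\ell\le2\Omega$.

**Smoothing the arrivals.** Batch $n$ is the set $X_n$ of packets that arrive in $(nT,(n+1)T]$. Put $\tilde X_n=X_n-T\lambda$. The policy simulates fictitious arrivals at negative times, so the sequences defined below are stationary.

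For $0\le l\le\ell$, cut the interval of batch $n$ into $2^lm$ pieces of length $M_l$. Let $a_{l,n}$ and $g_{l,n}$ be the sums of $a_{M_l}$ and $g_{M_l}$ over these pieces. Put $a_{-1,n}=\tilde X_n$ and $g_{-1,n}=0$, and let
$$
d_{l,n}=a_{l-1,n}-a_{l,n}=g_{l,n}-g_{l-1,n}.
$$
Since $a_{\ell,n}=0$, we have $\sum_{l=0}^\ell d_{l,n}=\tilde X_n$. We spread $d_{l,n}$ evenly over $2^l$ batches, by defining
$$
u_n=\sum_{l=0}^\ell\sum_{r=0}^{2^l-1}2^{-l}d_{l,n-r},\qquad
Z_n=\sum_{l=1}^\ell\sum_{r=0}^{2^l-1}\Big(1-\frac{r+1}{2^l}\Big)d_{l,n-r}.
$$
Comparing coefficients gives
$$
Z_n-Z_{n-1}=\tilde X_n-u_n.\tag{6}
$$
Thus $u_n$ is the planned deviation of service from its mean, and $Z_n$ is the fluctuation not yet served.

**Moderate load.** Apply Proposition 4.2 with $M=T/2$ to select $F_{n+1}\subset X_{n+1}$, with target
$$
y_{n+1}=T\lambda/2-Z_n.
$$
If this target is outside the permitted range, use $T\lambda/2$ instead. In either case the target is independent of $X_{n+1}$.

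At time $(n+2)T$, release the group $G_n=(X_n\setminus F_n)\cup F_{n+1}$, for $n\ge-1$. Serve the groups in order, using $\chi(G_n)$ slots for $G_n$.

**Heavy load.** Let $\delta=\varepsilon/(2N)$. During batch $n+1$, set
$$
x(t)=[\lambda+u_n/T]^++\delta\mathbf 1
$$
if this vector lies in $\langle\mathcal S\rangle$. Otherwise set $x(t)=\lambda+\delta\mathbf 1$, which lies in $\langle\mathcal S\rangle$.

Convert these rates into schedules by the emulation rule of [18, Sections 5.1 and 5.3]. That rule keeps the lag
$$
\int_0^\tau x(t)\,dt-\sum_{\tau'<\tau}\sigma(\tau')
$$
nonnegative and of total size at most $K(N+2)$. Its analysis uses only that the rates lie in $\langle\mathcal S\rangle$.

**The safeguard.** Fix integers $n^*$ and $B$, to be chosen in Lemma 5.6. The final policy runs in cycles, each starting from an empty network. It follows a fresh copy of the base policy until $n^*$ slots have passed or $|Q|\ge B$. Then, for at least one slot and until the network is empty, it uses a schedule that maximizes $\sum_i\sigma_i\log(1+Q_i)$.

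To state the result, define
$$
\psi(\eta)=\sum_i\lambda_i(e^{\eta_i}-1)-h(\eta),\qquad
\theta^\circ=\inf\Big\{\max_i\eta_i:\ \eta\in\mathbb R_+^N,\ \psi(\eta)>0\Big\}.
$$

**Theorem 5.1.** *For every switched network and every $\lambda$ with $\rho<1$, the queue vector under this online policy converges in distribution. The limit $Q$ has the following properties.*

1. *With an absolute constant $C$,*
$$
\mathbb E|Q|\le C\,\frac{|\lambda|}{1-\rho}\,\log(N+J)\,\log^4(2N).
$$
*In particular, (2) holds.*
2. *The tail exponent is*
$$
\lim_{z\to\infty}\frac1z\log\mathbb P(|Q|\ge z)=-\theta^\circ .
$$

### 5.2. Optimality

**The mean.** As in [18], we consider the worst rates of a given load. Let $\mathrm{OPT}(\mathcal S,\rho)$ be the supremum, over all $\lambda$ of load $\rho$, of the infimum of $\overline Q$ over online policies.

**Corollary 5.2.** *For every $\mathcal S$ and every $\rho\in(0,1)$,*
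$$
\frac12\cdot\frac{K\rho}{1-\rho}\le\mathrm{OPT}(\mathcal S,\rho)\le C\log(N+J)\log^4(2N)\cdot\frac{K\rho}{1-\rho}.
$$

*Proof.* Our policy is regenerative, so $\overline Q=\mathbb E|Q|$, and the upper bound follows. For the lower bound, take $\lambda=\rho\sigma$ with $|\sigma|=K$. Each of the $K$ active queues dominates a slotted $M/D/1$ queue, whose stationary mean is $\rho(2-\rho)/(2(1-\rho))$. ∎

This determines the scaling up to $O(\log^5(2N))$ whenever $J$ is polynomial in $N$. Examples include input-queued switches and all bipartite, interval and chordal interference graphs.

The dependence on $J$ is sharp. In the *$n$-pair network*, $2n$ queues are arranged in pairs and a schedule serves a subset of one pair. Its admissible region has $2^n$ constraints, one for each way of choosing a queue from every pair.

**Lemma 5.3.** *In the $n$-pair network with $\lambda_i=\rho/n$ and $\varepsilon\le c$, every policy has $\overline Q\ge cn/\varepsilon$.*

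*Proof.* Assume $\overline Q<\infty$. There are arbitrarily large $\tau$ with $\mathbb E|Q(\tau)|\le\overline Q+1$. Up to such a time, the expected number of slots with exactly one departure is at most $2\varepsilon\tau+\overline Q+1$.

Consider a window of $t\ge n$ slots. Sum, over the pairs, the absolute difference between the two arrival counts in the window. This sum has mean at least $c'\sqrt{nt}$, for an absolute constant $c'>0$. It is at most the total queue size at the two ends of the window plus the number of its slots with exactly one departure.

Averaging over windows gives $2\overline Q\ge c'\sqrt{nt}-2\varepsilon t$. Take $t=\lceil(c'/4\varepsilon)^2n\rceil$. ∎

Run $K/2$ such networks in parallel, with $n\ge\log K$. Then $\log(N+J)=O(n)$, and $\overline Q\ge cK\log(N+J)/\varepsilon$. So at most the factor $\log^4(2N)$ can be removed from (2).

Among perfect graphs, this example is essentially the only obstruction. Suppose that a perfect interference graph does not contain the graph of the $(w+1)$-pair network as an induced subgraph, where $w\ge1$. It then has at most $N^{2w}$ maximal cliques [1], so
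$$
\mathrm{OPT}(\mathcal S,\rho)\le CKw\log^5(2N)/(1-\rho).
$$

**The tail exponent.** The following lemma extends [18, Lemma 5.3] from the rows of $R$ to arbitrary weight vectors.

**Lemma 5.4.** *Under any policy with a limiting distribution,*
$$
\liminf_{z\to\infty}\frac1z\log\mathbb P(|Q|\ge z)\ge-\theta^\circ.
$$
*Moreover, $\theta^\circ\ge\theta^*$. Equality holds if and only if $\sum_{i\in I}\lambda_i=\rho\,h(\mathbf 1_I)$ for some nonempty set $I$.*

*Proof.* Let $\psi(\eta)>0$. By (3), $\eta\cdot Q(\tau)$ dominates the reflected random walk with steps $\eta\cdot(A(\tau+1)-A(\tau))-h(\eta)$. This walk has negative drift, and its steps have logarithmic moment generating function $t\mapsto\psi(t\eta)$. The positive root $t_0$ of this function is less than 1, and the stationary tail exponent of the walk is $-t_0$ [3]. The first claim follows because $\eta\cdot Q\le|Q|\max_i\eta_i$.

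If $0\le\eta\le\theta^*\mathbf 1$, convexity gives
$$
\sum_i\lambda_i(e^{\eta_i}-1)\le\lambda\cdot\eta/\rho\le h(\eta).
$$
Hence $\theta^\circ\ge\theta^*$. If $\theta^\circ=\theta^*$, compactness yields an $\eta\ne0$ for which both inequalities are equalities. Then $\eta=\theta^*\mathbf 1_I$, with $I$ as stated. Conversely, such an $I$ gives $\psi(\theta\mathbf 1_I)>0$ for all $\theta>\theta^*$. ∎

For example, suppose that a schedule serves either queue 1 or any two of the queues 2, 3, 4. For $\lambda=\rho(\frac12,\frac13,\frac13,\frac13)$ there is no such $I$. In this network, Theorem 5.1 strictly improves the exponent of [18].

### 5.3. Proof of Theorem 5.1

If $|\lambda|\le1/2$, the total queue size under the base policy is a slotted $M/D/1$ queue, with mean at most $2|\lambda|$. In Parts 1–3 we assume $|\lambda|>1/2$ and show that the base policy satisfies
$$
\sup_\tau\mathbb E|Q(\tau)|\le C|\lambda|D.\tag{7}
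$$
Part 4 treats the safeguard.

#### Part 1. The smoothed process

**Lemma 5.5.** *For each $n$, with probability at least $1-3Ne^{-L}$,*
$$
|Z_{n,i}|\le\lambda_iD\ \text{ for all }i,\qquad |R_ju_n|\le Ts_j/8\ \text{ for all }j.\tag{8}
$$
*Also $\|Z_{n,i}\|_{(4)}\le CD$.*

*Proof.* For $l\ge0$, the $i$th coordinate of $a_{l,n}$ is a sum of $2^lm$ independent centered variables bounded by $M_l\lambda_i$. It is therefore subgaussian with parameter $\lambda_iT/\sqrt{2^lm}$.

Batch $n-r$ enters $Z_n$ only through the vectors $a_{l,n-r}$ with $l\ge0$ and $2^{l+1}>r$, and their coefficients have modulus at most 1. Its contribution to $Z_{n,i}$ thus has parameter $C\lambda_iT/\sqrt{m(r+1)}$. The batches are independent and $r<2^\ell$. So, for large $C_2$, the variable $Z_{n,i}$ has parameter
$$
C\lambda_iT\sqrt{L/m}\le\lambda_iD/\sqrt{2L}.
$$
This proves both claims about $Z_n$.

Next, substitute $d_{l,n}=g_{l,n}-g_{l-1,n}$ in the definition of $u_n$. This splits $u_n$ into at most $2\ell+1\le L$ sums. Each sum is a linear combination of independent copies of some $g_{M_l}$, and its squared coefficients add up to at most $m$. By (5), $\|[u_n]_{M_0}\|_{(2L)}\le CL\sqrt{m\Lambda}$. Markov's inequality shows that, with probability at least $1-e^{-2L}$,
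$$
|R_ju_n|\le CL\sqrt{\Lambda Ts_j}+CL\sqrt{\Lambda m\Delta}\qquad\text{for all }j.
$$
We have $Ts_j\ge8C_3L^4\Lambda$, and the last term is at most $CL^4\Lambda T/D=C\varepsilon T/C_3$. For large $C_3$, each of the two terms is at most $Ts_j/16$. ∎

We will bound the effect of rare failures as follows. Let $\xi_n\ge0$ be identically distributed, with $\mathbb E\xi_n^2\le\alpha^2/4$. Suppose that the variables within each residue class modulo $r$ are independent. Then
$$
\mathbb E\sup_{k\ge0}\sum_{n-k<n'\le n}(\xi_{n'}-\alpha)\le r\,\mathbb E\xi_n^2/\alpha.\tag{9}
$$
Indeed, the supremum is at most the sum of the corresponding suprema over the $r$ classes. By Kingman's bound [3], each of these has mean at most $\operatorname{Var}\xi_n/(2(\alpha-\mathbb E\xi_n))$.

Below, $\xi_n$ depends only on batches $n-2^\ell,\dots,n+1$ and their private randomness. We may therefore take $r=2^\ell+2\le3\Omega$.

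#### Part 2. Moderate load

Call $n$ *good* if (8) holds for $n-1$ and $n$, and $[F_k-y_k]_{T/2}\le CL\sqrt\Lambda$ for $k=n,n+1$. By Lemma 5.5, Proposition 4.2 and Markov's inequality, $n$ is good with probability at least $1-e^{-L/2}$.

Let $n$ be good. Since $D\le T/8$, neither target was replaced. By (6),
$$
G_n=T\lambda+u_n+(F_{n+1}-y_{n+1})-(F_n-y_n).
$$
Hence, for large $C_3$,
$$
R_jG_n\le T(1-s_j)+Ts_j/8+CL\sqrt{\Lambda(Ts_j+\Delta)}\le T(1-\varepsilon/2).
$$
As $\varepsilon T\ge8C_3L^4\Lambda$, Lemma 4.3 gives $\chi(G_n)\le T-1$.

For every $n$ we have $\chi(G_n)\le|G_n|\le|X_n|+|X_{n+1}|$. Put $\xi_n=|G_n|\,\mathbf 1\{n\text{ is not good}\}$. Then $\chi(G_n)-T\le\xi_n-1$, and by Cauchy–Schwarz,
$$
\mathbb E\xi_n^2\le C(N\Omega)^2e^{-L/4}.
$$
Let $V_n$ be the number of slots still needed for earlier groups when $G_n$ is released. It satisfies $V_{n+1}=[V_n+\chi(G_n)-T]^+$. So (9), with $\alpha=1$, gives $K\,\mathbb EV_n\le1$.

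At a time in $[(n+2)T,(n+3)T)$, every packet present belongs to one of the batches $n,n+1,n+2$ or to a group earlier than $G_n$. The expected number of such packets is at most $3T|\lambda|+1$. This proves (7).

#### Part 3. Heavy load

The choice of $T$ gives
$$
2\sqrt{LT}\le D/N,\qquad 16NL\le D/\sqrt\Omega\le\varepsilon T\le D.
$$
Put $\tilde A(t)=A(t)-\lambda t$. Now call $n$ *good* if the following hold:

- (8) holds for $n-1$ and $n$;
- during each of the batches $n$ and $n+1$, every $\tilde A_i$ stays within $D/N$ of its value at the start of that batch;
- $X_{n,i}\ge T\lambda_i/2-2L$ for every $i$.

By Lemma 5.5 and Doob's inequality for the exponential martingales of $\tilde A_i$, the probability that $n$ is good is at least $1-e^{-L/2}$.

If $n$ is good, every coordinate of $T\lambda+u_n=X_n-Z_n+Z_{n-1}$ is at least $-2L$. Therefore
$$
R_j\big([\lambda+u_n/T]^++\delta\mathbf 1\big)\le1-\tfrac78s_j+2NL/T+\varepsilon/2\le1,
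$$
and the planned rate is used during batch $n+1$.

For $t=(n+1+\vartheta)T$ with $0\le\vartheta\le1$, define
$$
Y(t)=(1-\vartheta)(Z_{n-1}+\tilde X_n)+\vartheta Z_n+\tilde A(t)-\tilde A((n+1)T).
$$
These definitions agree at the batch boundaries. By (6), $dY=dA-(\lambda+u_n/T)\,dt$ during batch $n+1$. If $n$ is good, then $|Y_i|\le b_i:=\lambda_iD+2D/N$ throughout that batch.

Fix $i$, and put
$$
\xi_n=\Big(2\sup_{\text{batch }n+1}|Y_i|+|u_{n,i}|\Big)\mathbf 1\{n\text{ is not good}\}.
$$
The expression in parentheses has fourth moment at most $CD^4$, so $\mathbb E\xi_n^2\le CD^2e^{-L/4}$.

Let $t\le\tau$. Summing over the batches $n+1$ that meet $[t,\tau]$, all but at most two of which lie inside it, we obtain
$$
A_i(\tau)-A_i(t)-\int_t^\tau x_i\le2b_i+2\delta T+\sum_n(\xi_n-\delta T).
$$
Apply (9) with $\alpha=\delta T\ge D/(2N\sqrt\Omega)$. It shows that the supremum $W_i(\tau)$ of the left side over $t$ has mean at most $2b_i+2\delta T+D/N$.

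Finally, unrolling (3) gives
$$
Q_i(\tau)=\max_{0\le t<\tau}\Big(A_i(\tau)-A_i(t)-\sum_{t<\tau'<\tau}\sigma_i(\tau')\Big),
$$
where $t$ ranges over integers. The emulation lag is nonnegative, so $Q_i(\tau)$ is at most $W_i(\tau)+1$ plus the $i$th coordinate of the lag at time $\tau$. Summing over $i$,
$$
\mathbb E|Q(\tau)|\le2|\lambda|D+6D+N+K(N+2).
$$
Since $N+K(N+2)\le D$, this proves (7).

#### Part 4. Completing the proof

The following lemma is proved in Appendix C.

**Lemma 5.6.** *Take as the base policy any online policy with $\overline Q\le\gamma<\infty$, and let $\gamma'>\gamma$. For suitable $n^*$ and $B$, the safeguarded policy has a limiting distribution that satisfies*
$$
\mathbb E|Q|\le\gamma',\qquad \limsup_{z\to\infty}\frac1z\log\mathbb P(|Q|\ge z)\le-\theta^\circ.
$$

Combining this lemma with (7) and the definition of $D$ proves the first claim of the theorem. Combining it with Lemma 5.4 proves the second. ∎

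## 6. Discussion

The number of constraints affects the optimal queue size only through its logarithm. Lemma 5.6 shows in addition that the optimal tail exponent costs arbitrarily little in the mean. In particular, when (1) is smaller than (2), one can apply the safeguard to the policy of [18] instead.

Three questions remain open.

- We do not know how much of the factor $\log^4(2N)$ is necessary.
- When $J$ is exponential in $N$, the two sides of Corollary 5.2 can be far apart. Lemma 5.3 shows that the upper bound is nearly attained by some networks, but we do not determine the scaling of each such network.
- The policy knows $\lambda$, and the functions $a_M$ come from minimax arguments. We make no claim that it can be computed efficiently.

## Appendix A. Proof of Proposition 4.1

The proof is an induction on the scale. If a sample can be reweighted to be nearly admissible, it decomposes into schedules that nearly saturate the tight constraints. Each such schedule is an approximate linear relation among columns of $R$. These relations allow a larger sample to be reweighted just as accurately.

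We use the contraction principle [9, Section 4.2] in the following form. If the $\omega_p$ are independent fair signs and $\varphi$ is $\kappa$-Lipschitz, then for any functions $f$ and $t_p$ of an index $\zeta$,
$$
\mathbb E\sup_\zeta\Big(f(\zeta)+\sum_p\omega_p\varphi(t_p(\zeta))\Big)\le\mathbb E\sup_\zeta\Big(f(\zeta)+\kappa\sum_p\omega_pt_p(\zeta)\Big).\tag{10}
$$
To see this, treat one sign at a time. Write the sum of the two resulting suprema as a supremum over pairs $\zeta,\zeta'$, and apply the Lipschitz bound.

### A.1. Reduction to random signs

Let $U$ be a Poisson set with mean $2M\lambda$. Give its packets independent fair signs $\omega_p$, and let $i(p)$ be the type of $p$. A *residual at scale $M$* is a random vector of the form
$$
\Xi=\sum_{p\in U}(2\omega_p-c_p)e_{i(p)},\qquad |c_p|\le\tfrac18,
$$
where the $c_p$ may depend on $U$ and $\omega$.

Write $V\le_{\rm cx}\Xi$ if $\mathbb E\Psi(V)\le\mathbb E\Psi(\Xi)$ for all convex $\Psi$. By monotone approximation, it suffices to check Lipschitz $\Psi$. This relation forces equal means, and it is preserved under linear combinations of independent copies.

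**Lemma A.1.** *Let $\Xi$ be a residual at scale $M$, and let $X$ be a Poisson set with mean $x=M\lambda$. For either choice $z=x$ or $z=X$, there is a function $a$ such that*
$$
-z/4\le a(X)\le z/4\qquad\text{and}\qquad X-x-a(X)\le_{\rm cx}\Xi.
$$

*Proof.* Let $\Psi$ be convex and Lipschitz, with conjugate $\Psi^*$. Put $\varphi(t)=t+|t|/8$ if $z=x$, and $\varphi(t)=t-|t|/8$ if $z=X$. By convex duality,
$$
\begin{aligned}
\min_{-z/4\le a\le z/4}\Psi(X-x-a)
&=\sup_\zeta\Big(\sum_i\big(\zeta_i(X_i-x_i)-\tfrac14|\zeta_i|z_i\big)-\Psi^*(\zeta)\Big)\\
&=\sup_\zeta\Big(\sum_i\big(\varphi(\zeta_i)(X_i-x_i)-\tfrac18|\zeta_i|(X_i+x_i)\big)-\Psi^*(\zeta)\Big).
\end{aligned}
$$
By Jensen's inequality, the mean of the last expression does not decrease if $x$ is replaced by an independent copy $X'$ of $X$. The union of $X$ and $X'$ is distributed as $U$, and membership in $X$ or $X'$ assigns independent fair signs. By (10), the mean is therefore at most
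$$
\mathbb E\sup_\zeta\Big(\sum_{p\in U}\big(2\omega_p\zeta_{i(p)}-\tfrac18|\zeta_{i(p)}|\big)-\Psi^*(\zeta)\Big)
\le\mathbb E\sup_\zeta\big(\zeta\cdot\Xi-\Psi^*(\zeta)\big)=\mathbb E\Psi(\Xi).
$$

It remains to choose one function $a$ for all $\Psi$. The permitted functions on $\mathbb Z_+^N$ form a convex set that is compact under pointwise convergence. The quantity $\mathbb E\Psi(X-x-a(X))-\mathbb E\Psi(\Xi)$ is continuous and convex in $a$, and linear in $\Psi$. The minimax theorem therefore provides such an $a$. ∎

### A.2. Subsets of a sparse random set

**Lemma A.2.** *Let $0\preceq\mathsf G\preceq\mathsf W$ be symmetric matrices indexed by a finite set $U$, with $\mathsf W$ diagonal and positive definite. Let $Y$ contain each element of $U$ independently with probability $\pi$. For each $Y$, let $\mathfrak m_Y$ be a finite measure on the vectors $\sigma\in\{0,1\}^U$ supported in $Y$, with $\int\sigma_p\,d\mathfrak m_Y\le2$ for all $p$. Then*
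$$
\Big|\mathbb E\int\sum_{p\ne q}\mathsf G_{pq}\sigma_p\sigma_q\,d\mathfrak m_Y\Big|
\le C\Big(\pi^2\operatorname{tr}\mathsf W+\pi^{3/2}\sqrt{\operatorname{tr}\mathsf G\,\operatorname{tr}\mathsf W}\Big).
$$

*Proof.* For a matrix $\mathsf A$, let $\|\mathsf A\|_\square$ be the maximum of $v^{\mathsf T}\mathsf Av'$ over vectors with entries in $[-1,1]$. Grothendieck's inequality states that
$$
\Big|\sum_{p,q}\mathsf A_{pq}\langle f_p,f_q\rangle\Big|\le2\|\mathsf A\|_\square
$$
for vectors $f_p$ in the unit ball of a Hilbert space. Apply it in $L^2(\mathfrak m_Y)$. The left side of the lemma is then at most $4\,\mathbb E\|\mathsf G^0_{Y\times Y}\|_\square$, where $\mathsf G^0$ is $\mathsf G$ with its diagonal set to zero.

If $S$ is a uniformly random subset of $U$, then $\mathsf G^0=4\,\mathbb E_S\mathsf G_{S\times S^c}$. So it suffices to bound $\mathbb E\|\mathsf G_{(Y\cap S)\times(Y\setminus S)}\|_\square$ for fixed $S$. Here rows and columns are selected independently.

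Suppose that the rows of a matrix $\mathsf A$ are kept according to independent indicators $\delta_p$ with mean $\pi$. Symmetrization and (10) give
$$
\begin{aligned}
\mathbb E\max_{v}\sum_p\delta_p|(\mathsf Av)_p|
&\le\pi\|\mathsf A\|_\square+2\,\mathbb E\max_v\sum_p\omega_p\delta_p(\mathsf Av)_p\\
&\le\pi\|\mathsf A\|_\square+2\sqrt\pi\sum_q\|\mathsf A_{\cdot q}\|_2 .
\end{aligned}
$$
Applying this to the rows and then to the columns, we find
$$
\mathbb E\|\mathsf G_{(Y\cap S)\times(Y\setminus S)}\|_\square\le\pi^2\|\mathsf G\|_\square+4\pi^{3/2}\sum_q\|\mathsf G_{\cdot q}\|_2 .
$$
The hypothesis gives $\|\mathsf G\|_\square\le\operatorname{tr}\mathsf W$ and $\mathsf G\mathsf W^{-1}\mathsf G\preceq\mathsf G$. Finally, by Cauchy–Schwarz,
$$
\Big(\sum_q\|\mathsf G_{\cdot q}\|_2\Big)^2\le\operatorname{tr}\mathsf W\cdot\operatorname{tr}(\mathsf G\mathsf W^{-1}\mathsf G)\le\operatorname{tr}\mathsf W\operatorname{tr}\mathsf G.\qquad∎
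$$

### A.3. The induction

Regard $R_j$ also as a row vector indexed by packets, with entries $R_{j,i(p)}$. Let $b=32L$. We prove the following statement for all $0<M\le\Omega$.

**(H$_M$)** *For a Poisson set $U$ with mean $2M\lambda$, there is a $U\times U$ matrix $\mathsf B=\mathsf B(U)$ whose rows have Euclidean norm at most $1/b$, and such that*
$$
\Theta:=\max_j\frac{\|R_j(I-\mathsf B)\|_2^2}{Ms_j+\Delta}\qquad\text{satisfies}\qquad\|\Theta\|_{(L)}\le17 .
$$

**Step 1: (H$_M$) gives a small residual.** Let $\mathcal E$ be the event that $\max_p|(\mathsf B\omega)_p|\le1/16$. Put $c=2\mathsf B\omega$ on $\mathcal E$, and $c=0$ otherwise. The resulting residual $\Xi$ is odd in $\omega$, so it has mean zero. Moreover,
$$
R_j\Xi=2R_j(I-\mathsf B)\omega+R_jf,\qquad f=2\mathsf B\omega\,\mathbf 1_{\mathcal E^c}.
$$
Hoeffding's inequality gives $\mathbb P(\mathcal E^c\mid U)\le2|U|e^{-2L^2}$. Since $|f|\le|U|^{3/2}$,
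$$
\big\||f|\big\|_{(2L)}\le2e^{-L}\big\||U|\big\|_{(4L)}^2\le Ce^{-L}(N\Omega+L)^2\le1.
$$

Suppose that $J$ random variables are conditionally subgaussian with a common random parameter $v$. By the union bound, the maximum of their moduli has $(2L)$-norm at most $C\sqrt\Lambda\,\|v\|_{(2L)}$.

Take independent copies $\Xi_k$ and coefficients with $\sum_k\gamma_k^2\le1$. Apply this fact to the two parts of $R_j\sum_k\gamma_k\Xi_k/\sqrt{Ms_j+\Delta}$. For the first part, condition on the sets $U_k$ and take $v^2=4\sum_k\gamma_k^2\Theta_k$. For the second, use symmetry to multiply each $f_k$ by an independent sign, condition on the $f_k$, and take $v^2=\sum_k\gamma_k^2|f_k|^2$. Minkowski's inequality then gives
$$
\Big\|\Big[\sum_k\gamma_k\Xi_k\Big]_M\Big\|_{(2L)}\le C\sqrt\Lambda,\tag{11}
$$
where $C$ does not depend on $C_1$.

**Step 2: small scales.** If $M\le\Delta$, take $\mathsf B=0$. Then $\|R_j\|_2^2\le R_jU$, and $\mathbb Ee^{R_jU}\le e^{4M}$. Hence
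$$
\big\|\max_jR_jU\big\|_{(L)}\le4M+\log J+L\le5\Delta,
$$
and (H$_M$) holds.

**Step 3: schedules inside a subsample.** Let $\pi=c_0/b^2$, where $c_0$ is a small absolute constant fixed in Step 4. Put $M'=2\pi M\le M/2$. It remains to deduce (H$_M$) from (H$_{M'}$).

Keep each packet of $U$ independently with probability $\pi$. The resulting set $Y$ is Poisson with mean $M'\lambda$. Apply Step 1 at scale $M'$, and then Lemma A.1 with $z=Y$. We obtain a vector $y=Y-a(Y)$ such that
$$
\tfrac34Y\le y\le\tfrac54Y,\qquad t:=[y-M'\lambda]_{M'}\ \text{ satisfies }\ \|t\|_{(2L)}\le C\sqrt\Lambda.
$$
Put $\beta=1+t^2+t\sqrt\Delta$. Then $\|\beta\|_{(L)}\le C\sqrt{\Lambda\Delta}$. Since $t\sqrt{M's_j+\Delta}\le M's_j+\beta-1$, we have
$$
1\le M'+\beta-R_jy\le2M's_j+2\beta\qquad\text{for all }j.\tag{12}
$$

By (4) and (12), $y$ is a nonnegative combination of schedules with total weight $M'+\beta$. In each of these schedules, replace every served queue by a uniformly chosen packet of $Y$ of that type. This gives a measure $\mathfrak m_Y$ on subsets of $Y$, of total mass $M'+\beta$, under which each packet of $Y$ has mass in $[\frac34,\frac54]$.

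Now fix $U$. Let $\mathfrak m=\mathbb E[\mathfrak m_Y\mid U]$, whose total mass $\bar m$ is at least 1. Let $\bar\sigma=\int\sigma\,d\mathfrak m$, whose entries lie in $[\frac34\pi,\frac54\pi]$. The matrix
$$
\Sigma=\int\sigma\sigma^{\mathsf T}d\mathfrak m-\bar\sigma\bar\sigma^{\mathsf T}/\bar m
$$
is positive semidefinite. Every schedule satisfies $0\le1-R_j\sigma\le1$, so
$$
R_j\Sigma R_j^{\mathsf T}\le\int(1-R_j\sigma)^2d\mathfrak m\le\int(1-R_j\sigma)\,d\mathfrak m=:\frac{\pi v_j}4 .\tag{13}
$$
By (12),
$$
0<v_j\le16Ms_j+8\,\mathbb E[\beta\mid U]/\pi.\tag{14}
$$

**Step 4: the matrix $\mathsf B$.** We claim that some $\mathsf B$ makes all of the convex functions
$$
b^2\|\mathsf B_{p\cdot}\|_2^2\quad(p\in U),\qquad \|R_j(I-\mathsf B)\|_2^2/v_j\quad(j\le J)
$$
at most 1. Their maximum is coercive. By the minimax theorem, it suffices to show that every convex combination of them, with strictly positive weights $w_p$ and $\mu_j$, has minimum at most 1.

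Put $\mathsf W=b^2\operatorname{diag}(w)$ and $\mathsf H=\sum_j\mu_jR_j^{\mathsf T}R_j/v_j$. Define the symmetric matrix $\mathsf G$ by
$$
x^{\mathsf T}\mathsf Gx=\min_u\big(u^{\mathsf T}\mathsf Wu+(x-u)^{\mathsf T}\mathsf H(x-u)\big).
$$
Then $0\preceq\mathsf G\preceq\mathsf W$ and $\mathsf G\preceq\mathsf H$. Minimizing over $\mathsf B$ one column at a time shows that the minimum of the convex combination is $\operatorname{tr}\mathsf G$.

On the one hand, (13) gives
$$
\operatorname{tr}(\mathsf G\Sigma)\le\operatorname{tr}(\mathsf H\Sigma)\le\pi/4.
$$
On the other hand, $\sigma_p^2=\sigma_p$, $\operatorname{tr}\mathsf W\le b^2$ and $\bar\sigma^{\mathsf T}\mathsf G\bar\sigma\le2\pi^2\operatorname{tr}\mathsf W$. Separating the diagonal terms and applying Lemma A.2, we get
$$
\operatorname{tr}(\mathsf G\Sigma)\ge\pi\Big(\tfrac34\operatorname{tr}\mathsf G-Cc_0-C\sqrt{c_0\operatorname{tr}\mathsf G}\Big)\ge\pi\Big(\tfrac12\operatorname{tr}\mathsf G-\tfrac14\Big),
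$$
provided $c_0$ is small enough. Hence $\operatorname{tr}\mathsf G\le1$, which proves the claim.

For this $\mathsf B$, (14) and Jensen's inequality give
$$
\|\Theta\|_{(L)}\le16+\frac{8\|\beta\|_{(L)}}{\pi\Delta}\le16+\frac{C}{c_0\sqrt{C_1}}\le17
$$
when $C_1$ is large. This completes the induction.

**Conclusion.** For $M>1$, apply Lemma A.1 with $z=M\lambda$ to the residual of Step 1, and let $a_M$ be the resulting function. Then $g_M(X)\le_{\rm cx}\Xi$. Hence $a_M(X)$ has mean zero, and (11) implies (5). For $M\le1$, take $a_M=0$. Here $\mathsf B=0$, so $X-X'$ has the law of $\Xi/2$. Since $X-M\lambda\le_{\rm cx}X-X'$, (5) follows again. ∎

## Appendix B. Proof of Lemma 4.3

Let $k=\lceil8\log J\rceil+2$, $t_0=M+k$ and $t_1=\lceil t_0/2\rceil$. We first show that $t_0-t_1$ schedules can be removed from $G$ so that the remainder $G'$ satisfies $RG'\le t_1\mathbf 1$.

For $t_1\le t\le t_0$, put
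$$
\theta_t=\frac{t_1(t_1-1)}{t(t-1)}\in[\tfrac18,1],\qquad \Phi_t(G)=\sum_je^{-\theta_t(t-R_jG)}.
$$
Initially $\Phi_{t_0}(G)\le Je^{-k/8}\le1$.

Suppose that $\Phi_t(G)\le1$ and $t>t_1$. Then $RG\le t\mathbf 1$, so some random schedule $\sigma$ has mean $G/t$. Necessarily $\sigma\le G$. The variable $1-R_j\sigma$ lies in $[0,1]$ and has mean $(t-R_jG)/t$, so
$$
\mathbb Ee^{\theta_{t-1}(1-R_j\sigma)}\le e^{2\theta_{t-1}(t-R_jG)/t}.
$$
Since $\theta_{t-1}(1-2/t)=\theta_t$, this gives $\mathbb E\Phi_{t-1}(G-\sigma)\le\Phi_t(G)$. Some schedule therefore keeps the potential at most 1, and we can continue down to $t_1$.

One such phase replaces $M$ by $\lceil(M+k)/2\rceil$, and the number of slots it uses exceeds this decrease by $k$. After at most $\lceil\log_2M\rceil\le L$ phases, the remainder satisfies $RG\le(k+1)\mathbf 1$, and so $|G|\le N(k+1)$.

From then on, some schedule always removes at least a fraction $1/(k+1)$ of the remaining packets. Thus $(k+1)\log(N(k+1))+1$ further slots suffice. The total excess over $M$ is at most $CL\Lambda$. ∎

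## Appendix C. Proof of Lemma 5.6

In this appendix, implicit constants may depend on $\mathcal S$, $\lambda$, $\gamma$ and $\theta$.

**The second phase.** Let $H(x)=\int_0^x\log(1+y)\,dy$ and $V(q)=H^{-1}\big(\sum_iH(q_i)\big)$. Convexity gives $NH(|q|/N)\le H(V(q))\le H(|q|)$. Since $H(x)\sim x\log x$, it follows that $V(q)\sim|q|$ as $|q|\to\infty$. Also,
$$
\partial_iV(q)=\frac{\log(1+q_i)}{\log(1+V(q))}\in[0,1].
$$
As $|q|\to\infty$, the largest of these derivatives tends to 1, and a bounded change in $q$ changes $\nabla V$ by $o(1)$.

The second phase uses a schedule that maximizes $\sigma\cdot\nabla V(q)$, and we may assume $\sigma\le q$. Let $Q'$ be the next state. Dominated convergence gives, uniformly as $|q|\to\infty$,
$$
\log\mathbb E_qe^{\theta(V(Q')-V(q))}=\psi(\theta\nabla V(q))+o(1).
$$

The function $\psi$ is strictly convex along rays, so $\psi(\eta)<0$ whenever $\eta\ge0$ and $0<\max_i\eta_i<\theta^\circ$. Fix $0<\theta<\theta^\circ$. By compactness, $e^{\theta V}$ contracts in mean by a fixed factor outside a finite set. By Jensen's inequality, the drift of $V$ there is at most a negative constant. The drift of $V^2$ is then at most a negative multiple of $V$ outside a finite set.

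The empty state is accessible from every state. Let $\tau_0$ be the first positive time at which it is visited. The drift criterion [12, Theorem 14.2.3] gives
$$
\mathbb E_q\sum_{\tau<\tau_0}e^{\theta V(Q(\tau))}=O(e^{\theta|q|}),\qquad
\mathbb E_q\sum_{\tau<\tau_0}(1+|Q(\tau)|)=O(1+|q|^2).\tag{15}
$$

**The first phase.** Run the base policy alone, and let $\tau_B$ be the first time at which $|Q|\ge B$. Let $n\to\infty$ along times at which $\mathbb E|Q(n)|\le\gamma+1$.

At most $N$ packets leave in a slot. So if $B\le n$ and $\tau_B\le n$, then
$$
\sum_{\tau\le2n}\big[\min(|Q(\tau)|,B)-B/2\big]^+\ge\frac{B^2}{16N}.
$$
Summed over all powers of two $B$, the left sides total at most $\sum_{\tau\le2n}|Q(\tau)|$, which has mean $O(n)$. Hence some power of two $B\in[n^{0.6},n^{0.7}]$ satisfies $B^2\,\mathbb P(\tau_B\le n)=o(n)$. In particular, $\mathbb P(\tau_B\le n)\to0$.

Take this $B$ and $n^*=n$, and let $\tau^*=\min(n,\tau_B)$. Then $\mathbb E\tau^*=(1-o(1))n$. With $\alpha=|A(1)|$,
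$$
\mathbb E|Q(\tau^*)|^2\le B(\gamma+1)+4B^2\,\mathbb P(\tau_B\le n)+4n\,\mathbb E[\alpha^2;\alpha>B]=o(n).
$$

**Whole cycles.** By (15), a cycle has mean length $(1+o(1))n$, and the expected sum of $|Q|$ over a cycle is at most $(\gamma+o(1))n$. The cycles are independent and identically distributed, and the lengths $n+1$ and $n+2$ both have positive probability. The regenerative limit theorem [3] gives a limiting distribution, and its mean is at most $\gamma'$ when $n$ is large.

Fix such an $n$. The first phase lasts at most $n$ slots and has $|Q|<B$. Also $|Q(\tau^*)|\le|A(n)|$, which has all exponential moments. By (15), the limit therefore satisfies $\mathbb Ee^{\theta V(Q)}<\infty$ for every $\theta<\theta^\circ$. Since $V(q)\sim|q|$, the tail bound follows. ∎
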